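\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prp}{Proposition}[section]
\newtheorem{lmm}[prp]{Lemma}

\def\lra{\longrightarrow}
\def\lr#1{\langle#1\rangle}
\def\ov#1{\overline{#1}}
\def\git{/\!\!/}
\def\C{\mathbb C}\def\E{\mathbb E}\def\P{\mathbb P}\def\Q{\mathbb Q}\def\T{\mathbb T}
\def\cF{\mathcal F}\def\cH{\mathcal H}\def\cJ{\mathcal J}\def\cM{\mathcal M}
\def\cN{\mathcal N}\def\cS{\mathcal S}\def\O{\mathcal O}
\def\g{\mathfrak g}\def\m{\mathfrak m}
\def\sL{\mathsf L}\def\sP{\mathsf P}\def\bZ{\mathbf Z}
\def\Aut{\textnormal{Aut}}\def\Hom{\textnormal{Hom}}\def\GL{\textnormal{GL}}
\def\Gr{\textnormal{Gr}}\def\rk{\textnormal{rk}}\def\tr{\textnormal{tr}}
\def\vir{\textnormal{vir}}\def\loc{\textnormal{loc}}
\def\qed{\hfill$\square$}

\begin{document}

\title{The Genus-One Hyperplane Relation\\ for Gauged Linear Sigma Models}
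\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We express the genus-one invariants of a gauged linear sigma model,
with any reductive gauge group and in any orbifold phase, in terms of
equivariant genus-one invariants of GIT quotients of vector spaces.
This gives a genus-one hyperplane relation for zero loci of sections of
vector bundles that need not be ample or split.
As an application, we obtain a mirror formula for the genus-one
Gromov-Witten invariants of Calabi-Yau zero loci in Grassmannians.
The proof lifts the genus-one virtual class to a divisor class on a conic
Lagrangian variety and then classifies all natural classes of this kind.
\end{abstract}

{\setlength{\parskip}{0pt}\tableofcontents}

\section{Introduction}
\label{intro_sec}

Suppose $X$ is the zero locus of a section of a vector bundle $E\lra Y$.
Most computations of the Gromov-Witten invariants of~$X$ begin by moving
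the problem to~$Y$, where a torus action is available.
In genus zero and for convex~$E$, it is enough to insert the Euler class of
the bundle with fibers $H^0(C;u^*E)$.
In genus one, $H^1(C;u^*E)$ need not vanish, and this hyperplane relation fails.

For complete intersections in~$\P^n$, the group $H^1(C;u^*E)$ is nonzero only if
$u$ contracts a genus-one subcurve.
Li and Zinger~\cite{LZ} proved the hyperplane relation for reduced invariants,
which discard the excess contribution of such maps.
Zinger~\cite{Z1} computed this contribution and, together with~\cite{Z2},
obtained a closed genus-one formula for Calabi-Yau hypersurfaces that includes
the prediction of~\cite{BCOV}.
Popa~\cite{Po} extended it to complete intersections.
Kim and Lho~\cite{KLho} reproved these results using quasimaps without marked points,
which have no contracted components; see \cite{Lho,LhO,GR} for related cases.

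The hyperplane relations used in these works rest on the ampleness of the summands of~$E$.
Without ampleness, $H^1(C;u^*E)$ can be nonzero for maps from smooth curves
of arbitrarily large degree.
This already happens for the bundle on $\Gr(2,n)$ that cuts out
the variety of lines on a hypersurface.
The logarithmic approach of~\cite{CJR} requires no ampleness,
but its answer involves new unknowns, the effective invariants.

In this paper we determine the full correction.
Theorem~\ref{main_thm} applies to a gauged linear sigma model (GLSM) given by
a representation~$V$ of any reductive group~$G$ and an invariant polynomial~$W$;
zero loci in GIT quotients are a special case.
There is one term for each conjugacy class of stabilizers~$H$ of closed $G$-orbits in~$V$.
This term is a Chern number of a quotient built from the fixed space~$V^H$.
Its coefficients solve a triangular system whose input consists of
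equivariant invariants of the quotients of the slice representations,
which carry no potential.
If these quotients have isolated torus-fixed points, Givental's formula~\cite{Gi}
computes their Gromov-Witten invariants from genus-zero data.
Theorem~\ref{cy_thm} carries this out for Calabi-Yau zero loci in Grassmannians,
in every dimension.

{\it Remark:} The method is specific to genus one.
For a general~$G$, Theorem~\ref{main_thm} reduces the problem to quotients of
vector spaces, but does not evaluate their invariants.
The passage from GLSM invariants to Gromov-Witten invariants uses \cite{CJW} and~\cite{Zh},
which require the equations of~$X$ to form a regular sequence;
Theorem~\ref{main_thm} itself has no such hypothesis.

The idea of the proof is visible for constant maps.
Their virtual class is the homogenized Chern class $c_t(TY)$ evaluated at $t=-\lambda$,
where $\lambda$ is the Hodge class.
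Passing from $Y$ to~$X$ multiplies $c_t(TY)$ by $e(E)/c_t(E)$.
This division makes sense for a formal variable~$t$, but not after
imposing the relation $\lambda^2=0$.
We show that the virtual class in positive degree also has a canonical lift
to a polynomial in~$t$.
Every covector on the affine quotient $V\git G$ gives a cosection of
the obstruction sheaf.
Localizing by all of these cosections at once puts the virtual class on
a conic Lagrangian variety, and the dimension of this variety is too small
for the relation $\lambda^2=0$ to lose any information.

The tools are the cosection localization of Kiem and Li~\cite{KL},
the $p$-fields of Chang and Li~\cite{CL}, and Luna's slice theorem~\cite{Lu1}.
Attaching a conic Lagrangian cycle to a virtual class is an idea of
Behrend~\cite{Be}, in the setting of symmetric obstruction theories;
\cite{Kin} and~\cite{Sch} give other microlocal treatments of quasi-smooth spaces.
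The recovery of Chern classes from conormal cycles is due to Sabbah and Ginzburg;
see~\cite{AMSS}.

Subsection~\ref{inv_subs} fixes notation, and Subsection~\ref{mainthm_subs}
states the main theorem.
Subsection~\ref{cy_subs} deduces the mirror formula and works out an example.
The proof of Theorem~\ref{main_thm} occupies Section~\ref{pf_sec}.
We introduce natural systems of conormal classes in Subsection~\ref{conorm_subs}
and classify them in Subsection~\ref{class_subs}.
Subsections~\ref{gysin_subs} and~\ref{lift_subs} show that the virtual class
defines such a system, and Subsection~\ref{comp_subs} extracts the invariants from~it.

\section{Overview}
\label{overview_sec}

\subsection{Genus-One Invariants}
\label{inv_subs}

We work over~$\C$ and use Chow groups with rational coefficients.
Equivariant integrals over noncompact spaces are defined by localization~\cite{EG}.
They are rational functions on the Lie algebra of the torus, with the Euler class
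of a representation being the product of its weights.
If $F$ is a vector bundle of rank~$k$, let
$$c_t(F)=\sum_{i=0}^k c_i(F)\,t^{k-i}.$$

Let $G$ be a reductive group, not necessarily connected, and $\theta$ a character of~$G$.
Let $V$ be a representation of~$G$ whose $\theta$-semistable locus $V^{ss}$ is
nonempty and consists of stable points.
Fix a homomorphism $\beta$ from the character group of~$G$ to~$\Q$ with $\beta(\theta)>0$.

Suppose $U$ is a smooth affine $G$-variety whose semistable points are stable.
We denote by $Q_\beta(U)$ the moduli stack of $0^+$-stable genus-one
degree-$\beta$ quasimaps to $[U^{ss}/G]$ without marked points.
It is proper over the affine quotient $U\git G$ and has a perfect obstruction theory;
see \cite[Theorem~2.7]{CCK}.
Each domain is either a smooth curve or a cycle of rational curves with balanced
orbifold nodes.
Thus, the dualizing sheaf of the universal curve~$\pi$ is the pull-back of
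the Hodge line bundle~$\E$.
Let $\lambda=c_1(\E)$.

The virtual dimension of $Q_\beta(V)$ is $\beta(\det V)$.
Fix a homogeneous polynomial~$\alpha$ of this degree in the classes $\pi_*c(\mathcal P)$,
where $c\in A^*(BG)$ and $\mathcal P$ is the universal $G$-bundle.
These classes are the insertions at light marked points.
In the Calabi-Yau case, $\det V$ is trivial and $\alpha=1$.

A {\tt GLSM} consists of $(V,G,\theta)$ as above, a $G$-invariant polynomial $W$ on~$V$,
and a linear $\C^*$-action $\rho$ on~$V$ that commutes with~$G$ and for which $W$ is homogeneous
of some degree $a>0$.
We require that
\begin{enumerate}[label=(G\arabic*)]
\item\label{G1} the critical locus of $W$ on $[V^{ss}/G]$ is proper;
\item\label{G2} the origin is the only $\rho$-fixed point of $V\git G$.
\end{enumerate}
The equivariant parameter of~$\rho$ will be denoted by~$\mu$.
Let $Q^W_\beta$ be the stack defined in the same way as $Q_\beta(V)$, but with
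the additional datum of an $a$-th root of the line~$\E$ and with $V$ twisted by this root
via~$\rho$.
Contraction with $dW$ is a cosection of its obstruction sheaf.
Its degeneracy locus is proper by~\ref{G1}, and we put
$$\lr{\alpha}^W_\beta=a\int_{[Q^W_\beta]^{\loc}}\alpha\in\Q.$$
In the setting of~\cite{FJR}, $Q^W_\beta$ is a gerbe of order~$a$ over
the space of unmarked $0^+$-stable LG-quasimaps, and the factor~$a$ compensates for this.

Zero loci fit into this setting as follows.
Let $V_0$ and $E$ be representations of~$G$, with $V_0\git G$ a point and
$V_0^{ss}$ consisting of stable points.
Let $s\!:V_0\lra E$ be an equivariant polynomial map whose components form
a regular sequence and whose zero locus $X\subset[V_0^{ss}/G]$ is smooth.
Take
$$V=V_0\oplus E^*,\qquad W(x,p)=p\big(s(x)\big),\qquad a=1,$$
with $\rho$ scaling~$E^*$.
Suppose $V^{ss}$ consists of stable points and the critical locus of $W$ on $[V^{ss}/G]$ is~$X$;
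both hold if $V^{ss}=V_0^{ss}\times E^*$.
The space of quasimaps to $[V_0^{ss}/G]$ with $p$-fields is then an open neighborhood of
the degeneracy locus in~$Q^W_\beta$.
By \cite[Theorem~1.1.1]{CJW}, the quasimap invariant of~$X$ is
\begin{equation}\label{pfield_e}
\lr{\alpha}^X_\beta=(-1)^{\beta(\det E)}\lr{\alpha}^W_\beta .
\end{equation}

\subsection{Main Theorem}
\label{mainthm_subs}

Let $Gx$ be a closed orbit in a smooth $G$-variety~$U$ with a good quotient.
Its stabilizer~$H$ is reductive.
Denote by $N$ the sum of the nontrivial $H$-isotypic components of $T_xU/\g x$.
The $G$-conjugacy class of $(H,N)$ is the {\tt type} of the orbit.
Let $\cS$ be the finite set of types that occur in~$V$.
Each $S=(H,N)$ in~$\cS$ is determined by~$H$, because $N$ is the nontrivial part of
the virtual representation $V-\g/\mathfrak h$.
We write $S\prec S'$ if $H$ is conjugate to a proper subgroup of~$H'$.

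For $S=(H,N)$ in~$\cS$, let $J$ be the normalizer of $H$ in~$G$ and $L=J/H$.
The {\tt slice} of type~$S$ is
$$U_S=G\times_HN .$$
Since $[U_S/G]=[N/H]$, the stack $Q_\beta(U_S)$ parametrizes quasimaps to
the GIT quotient of the vector space~$N$.
Let $K_S$ be the group of $G$-equivariant automorphisms of the vector bundle
$U_S\lra G/H$, which are allowed to move the base.
It is an extension of $L$ by $\Aut_H(N)$, and its center contains the scalar
multiplication on~$N$.
Define
\begin{equation}\label{FM_e}
F_S=\int_{[Q_\beta(U_S)]^{\vir}}\alpha,\qquad
M_S=\int_{[Q_\beta(U_S)]^{\vir}}\lambda\,\alpha,
\end{equation}
where the integrals are equivariant for the connected center of~$K_S$.
Let $\m_S$ be the space of rational characters of~$K_S$.
We view them as linear functions on the Lie algebra of this center.

\begin{lmm}\label{flag_lmm}
There is a smooth projective $L$-variety $P_S$ with $\chi(P_S)\neq0$ and with an ample
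linearization for which every semistable point of $V^H\times P_S$ is stable.
\end{lmm}

{\it Proof.}
Embed $L$ in $\GL_k$ so that a maximal torus $T_L$ is diagonal.
Let $P_S$ be the complete flag variety of~$\C^k$, linearized by
a strictly dominant weight~$\kappa$.
Only finitely many tori $T'\subset T_L$ occur as identity components of
$T_L$-stabilizers on $V^H\times P_S$.
If there is a strictly semistable point, then some nontrivial $T'$ fixes a semistable point.
It must act trivially on the fiber of the linearization, and so some permutation of~$\kappa$
vanishes on~$T'$.
A generic $\kappa$ avoids this.\qed

Fix any such~$P_S$.
For $U=V$ or $U=U_{S'}$, we call
$$\cH_S(U)=\big[(U^H\times P_S)^{ss}\big/L\big]$$
the {\tt Higgs branch} of type~$S$.
It is a smooth Deligne-Mumford stack.
It is proper over $U\git G$, since $U^H\git L\lra U\git G$ is finite~\cite{Lu2}.
The stack $\cH_S(U_{S'})$ is empty unless $S\preceq S'$, and $\cH_S(U_S)=P_S$.

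Every element of $\m_S$ defines an equivariant divisor class on $\cH_S(U)$, as follows.
The stabilizer $\tilde J$ of $[1,0]\in U_S$ in $G\times K_S$ is an extension
of $K_S$ by~$H$, and also of $J$ by $\Aut_H(N)$.
Let $o$ run over the $J$-orbits of the irreducible $H$-representations occurring in~$N$,
and let $N_o\subset N$ be the corresponding summand.
A rational character of~$\tilde J$ has a unique expression
$$\zeta+\sum_o k_o\det N_o,$$
with $\zeta$ a rational character of~$J$ and $k_o\in\Q$.
The space $\m_S$ consists of the characters that are trivial on~$H$.
Replacing $N_o$ by the $o$-isotypic part of the virtual bundle $TU|_{U^H}-\g/\mathfrak h$
gives a rational $J$-line bundle on~$U^H$ on which $H$ acts trivially,
and so a class on~$\cH_S(U)$.
On $\cH_S(U_S)=P_S$, this class is the original character.

We look for elements $\ell_S\in\Q t\oplus\m_S$, one for each $S\in\cS$, such that
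\begin{equation}\label{rec_e}
\sum_{S\preceq S'}\int_{\cH_S(U_{S'})}\ell_S\,c_t(T\cH_S)
\equiv tF_{S'}-M_{S'} \mod t^2 \qquad\forall\,S'\in\cS .
\end{equation}
The $S=S'$ term on the left is $\chi(P_{S'})\ell_{S'}$.
Thus, \eqref{rec_e} is a recursion that gives $\ell_{S'}$ in terms of
$F_{S'}$, $M_{S'}$, and the $\ell_S$ with $S\prec S'$.
It involves neither $W$ nor~$\rho$.

\begin{thm}\label{main_thm}
The system~\eqref{rec_e} has a unique solution $(\ell_S)_{S\in\cS}$.
For every GLSM $(V,G,\theta,W,\rho)$,
\begin{equation}\label{main_e}
\lr{\alpha}^W_\beta=\sum_{S\in\cS}\;
\int_{\cH_S(V)}\ell_S\,c_t(T\cH_S)\;\bigg|_{\mu=-1/a,\;t=1}\,,
\end{equation}
where the integrals are $\rho$-equivariant.
\end{thm}

If $H$ is finite, then $Q_\beta(U_S)$ is empty and $\ell_S=0$.
Suppose $V^G=0$, and denote the type of the origin by~$0$.
If all other types have finite stabilizers, as for complete intersections in~$\P^n$,
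then \eqref{main_e} reduces to $F_0+M_0$ evaluated at $\mu=1/a$.
If $V=V_0\oplus E^*$ and $V^{ss}=V_0^{ss}\times E^*$, Serre duality and $\lambda^2=0$ give
\begin{equation}\label{naive_e}
(F_0+M_0)\big|_{\mu=1}=(-1)^b\int_{[Q_\beta(V_0)]^{\vir}}\alpha\,
c_b\big(R\pi_*(\mathcal P\times_GE)\big),\qquad b=\beta(\det E).
\end{equation}
This is the expression predicted by the naive hyperplane relation.
The other types with infinite stabilizers account for its failure.

\subsection{Genus-One GW-Invariants of Calabi-Yau Zero Loci}
\label{cy_subs}

Let $\gamma$ be the tautological bundle over a Grassmannian and $h=c_1(\gamma^*)$.
Fix $0<r<n$ and a direct sum $\sP$ of Schur functors of nonempty partitions
with at most $r$~rows.
For $0\le j\le r$, let
$$X_j\subset\Gr(j,n)$$
be the zero locus of a general section of $\sP(\gamma)^*$; thus $X_0$ is a point.
The GLSM for $X=X_r$ has
$$G=\GL_r,\qquad V=\Hom(\C^r,\C^n)\oplus\sP(\C^r).$$
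If $x$ is not injective, scaling a line in its kernel destabilizes $(x,p)$.
Thus, $V^{ss}=V_0^{ss}\times\sP(\C^r)$.

We first describe the slices.
Suppose the orbit of $(x,p)$ is closed and $x$ has rank~$j$.
Write $\C^r=\C^j\oplus\ker x$.
Scaling $\ker x$ to zero, we may assume that $p\in\sP(\C^j)$.
The stabilizer of $(x,p)$ is then a reductive subgroup of
$\Hom(\C^j,\ker x)\rtimes\GL(\ker x)$ containing $\GL(\ker x)$, and so it is $\GL_{r-j}$.
Let $\cJ$ be the set of all $j<r$ that occur in this way; it contains~$0$.
For $i\in\cJ$, define $\sP_i$ on vector spaces $A$ of dimension at most $r-i$ by
$$\sP(\C^i\oplus A)=\sP(\C^i)\oplus A^{\oplus i}\oplus\sP_i(A).$$
The slice representation of type~$i$ is $\Hom(\C^{r-i},\C^{n-i})\oplus\sP_i(\C^{r-i})$.
For $i\le j\le r$, let
$$Y_{i,j}=\hbox{total space of}~~\sP_i(\gamma)\lra\Gr(j-i,n-i).$$
The GIT quotient of the $i$-th slice is $Y_i\equiv Y_{i,r}$.
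For type~$j$, $L=\GL_j$, and we can take $P_j$ to be a point linearized by
the restriction of~$\theta$.
With this choice, $\cH_j(U_i)=Y_{i,j}$ and $\cH_j(V)=Y_{0,j}$.

From now on assume that $c_1(\sP(\gamma)^*)=nh$ on $\Gr(r,n)$, so that $X$ and all $Y_i$
are Calabi-Yau.
We sum $F_i$, $M_i$, and $\ell_i$ over all degrees $d>0$ with the weights~$q^d$.
Write the quasimap $I$-function of~$X$ as $I_0(q)+I_1(q)h/z+O(z^{-2})$, and let
$$T=\ln q+I_1(q)/I_0(q)$$
be the {\tt mirror map}.
Denote by $N_1^d(X)$ the genus-one degree-$d$ GW-invariant of~$X$.
If the equations of $X$ form a regular sequence on $\Hom(\C^r,\C^n)$,
the wall-crossing formula conjectured in~\cite{CK} and proved in
\cite[Corollary~1.11.3]{Zh}, along with the dilaton and divisor relations, gives
\begin{equation}\label{wc_e}
\sum_{d=1}^{\infty}e^{dT}N_1^d(X)=\sum_{d=1}^{\infty}q^d\lr{1}^X_d
+\frac{\chi(X)}{24}\ln I_0+\frac{T-\ln q}{24}\int_Xh\,c_{\dim X-1}(TX).
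\end{equation}

A maximal torus of the automorphism group of the $i$-th slice representation
acts on $Y_i$ with isolated fixed points~$p$.
The equivariant quantum cohomology of~$Y_i$ is therefore semisimple.
Along the mirror map of~$Y_i$, let $u_p$ be its canonical coordinates and
$\Delta_p^{-1}$ the squared norms of its idempotents.
Let $R_p$ be the diagonal entries of the linear term of its $R$-matrix,
normalized so that $-12R_p|_{q=0}$ is the sum of the reciprocals of the weights of~$T_pY_i$.
All of these are genus-zero quantities.
Givental's formula and the equivariant form of the wall-crossing formula give
\begin{equation}\label{giv_e}
dF_i\equiv\sum_p\Big(\frac{d\ln\Delta_p}{48}+\frac{R_p\,du_p}{2}\Big)
-\frac{\chi(Y_i)}{24}\,d\ln I_0^{Y_i},\qquad
dM_i\equiv\frac1{24}\sum_pdu_p,
\end{equation}
modulo constant multiples of $dq/q$.\footnote{Givental's formula is proved in~\cite{Gi}
for compact targets and concave bundle spaces;
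for general total spaces it follows from \cite{CG} and~\cite{Te}.
The second identity is obtained by applying the first to $Y_i\times\C$.
If $w$ is the weight on~$\C$, this replaces $F_i$ by $F_i-M_i/w$ and
$R_p$ by $R_p-1/(12w)$.}
Since $F_i$ and $M_i$ vanish at $q=0$, they are determined by~\eqref{giv_e}.

\begin{thm}\label{cy_thm}
Let $X=X_r$ be a Calabi-Yau zero locus as above whose equations form a regular
sequence on $\Hom(\C^r,\C^n)$. Then
\begin{equation*}\begin{split}
\sum_{d=1}^{\infty}e^{dT}N_1^d(X)
&=\frac{\chi(X)}{24}\ln I_0(q)+\frac{T-\ln q}{24}\int_Xh\,c_{\dim X-1}(TX)\\
&\qquad+\sum_{j\in\cJ}\int_{X_j}\ell_j\big((-1)^nq\big)\Big|_{\mu=-1,\,t=1}\;c(TX_j),
\end{split}\end{equation*}
where the series $\ell_j$ are determined by~\eqref{giv_e} and
$$\sum_{j\in\cJ,\,j\ge i}\int_{Y_{i,j}}\ell_j\,c_t(TY_{i,j})\equiv tF_i-M_i\mod t^2
\qquad\forall\,i\in\cJ.$$
\end{thm}

The regularity condition holds if and only if $\dim X_j+jr\le\dim X+r^2$
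for every $j<r$ with $X_j\neq\emptyset$, as can be seen by stratifying $\Hom(\C^r,\C^n)$ by rank.

To deduce Theorem~\ref{cy_thm}, we localize the integral over $Y_{0,j}$
in~\eqref{main_e} to the zero section.
If $x_1,x_2,\ldots$ are the Chern roots of $\sP(\gamma)^*$, the fiber directions contribute
$$\prod_k\frac{\mu+t-x_k}{\mu-x_k}\bigg|_{\mu=-1,\,t=1}=\prod_k\frac{x_k}{1+x_k}.$$
Thus, the $j$-th term in~\eqref{main_e} is $\int_{X_j}\ell_j\,c(TX_j)$.
The theorem now follows from \eqref{pfield_e} and~\eqref{wc_e}.

{\it Example:}
Let $r=2$, $\sP=\textnormal{Sym}^k$ with $k\ge3$, and $n=k(k+1)/2$.
Then $X$ is the variety of lines on a general degree-$k$ hypersurface in~$\P^{n-1}$;
it is Calabi-Yau of dimension $k^2-5$.
Here $\cJ=\{0,1\}$, and $Y_1$ is the total space of
$\O(-2)\oplus\ldots\oplus\O(-k)$ over~$\P^{n-2}$.
The series $F_1$ is computed in closed form in~\cite{LhO}.
If $w_i'$ and $w_i$ are the weights on the slice representation, then $du_p=y_p\,dq/q$,
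where the $y_p$ are the roots of
$$\prod_{i=1}^{n-1}(y+w_i')=q\prod_{i=2}^k(w_i-iy)^i .$$
Summing the roots, we find from~\eqref{giv_e} that
$$M_1=D\cdot\Big(\sum_i w_i'+\sum_i w_i\Big),\qquad\hbox{where}\quad
D=\frac1{24}\ln\Big(1-q\prod_{i=2}^k(-i)^i\Big).$$
On $Y_{0,1}$, the sum of the weights becomes the class $k\mu-(n-k)h$.
Thus, $\ell_1=tF_1-D\,(k\mu-(n-k)h)$.
Solving~\eqref{rec_e} for~$\ell_0$, we obtain
\begin{equation}\label{lines_e}\begin{split}
\sum_{d=1}^{\infty}(-1)^{nd}q^d\lr{1}^X_d
&=(F_0+M_0)\big|_{\mu=1}+nkD\\
&\qquad-\int_{\P^{n-1}}\big(F_1+kD+(n-k)Dh\big)\frac{(1+h)^n}{1+kh}.
\end{split}\end{equation}

The case $k=3$ provides a check.
The right-hand side of~\eqref{lines_e} is then $F_0+M_0+21F_1+54D$.
The degree-one moduli spaces for $\Gr(2,6)$ and~$\P^4$ are the products of $\ov\cM_{1,1}$
with a two-step flag variety and with~$\P^4$, respectively.
Integrating over them gives $F_0+M_0=18q+\ldots$ and $F_1=3q+\ldots$, while $D=\frac92q+\ldots$.
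Thus,
$$\lr{1}^X_1=18+63+243=324.$$
On the other hand, $X$ is holomorphic symplectic, so that $N_1^d(X)=0$ and $c_3(TX)=0$.
Since $\chi(X)=324$ and $I_0=1-24q+\ldots$, \eqref{wc_e} also gives~$324$.
The naive expression~\eqref{naive_e} gives~$18$.

\section{Proof of Theorem~\ref{main_thm}}
\label{pf_sec}

\subsection{Systems of Conormal Classes}
\label{conorm_subs}

The induction in Subsection~\ref{class_subs} requires a class of $G$-varieties
that is closed under deformation to the normal cone.
A {\tt model} is a smooth $G$-invariant morphism $U\lra B$ to a smooth quasi-affine
base, with an action of a reductive group $\Gamma$ on this morphism commuting with~$G$,
such that
\begin{enumerate}[label=(M\arabic*)]
\item $U$ has a good quotient $\varphi\!:U\lra Z$, with $Z$ quasi-affine;
\item the type of every closed orbit in $U$ belongs to~$\cS$.
\end{enumerate}
For example, $(V,\rho)$ and $(U_S,K_S)$ are models over a point.
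Dimensions below are taken separately on each connected component.

By~\cite{Lu1}, near a point of type $S=(H,N)$ a model is isomorphic to
$B\times\C^k\times U_S$, \'etale locally over~$Z$.
Therefore, the locus $Z_S\subset Z$ of points of type~$S$ is smooth over~$B$, and
$U^H\cap\varphi^{-1}(Z_S)$ is a principal $L$-bundle over it.
Furthermore, every fiber of~$\varphi$ is isomorphic to a fiber of $V\lra V\git G$.
Since stability and semistability can be tested on these fibers,
the stacks $Q_\beta(U)$ and $\cH_S(U)$ are Deligne-Mumford and proper over~$Z$ for every model.
The elements of~$\m_S$ define classes on $\cH_S(U)$ as before.

Let $\T=\C^*$ be an additional torus, acting trivially on~$Z$,
with equivariant parameter~$t$.
Since $Z$ is quasi-affine, there is a $\Gamma$-equivariant vector bundle $\cF$ on~$Z$
with a surjection $\cF\lra\Omega_{Z/B}$.
Let $\T$ act on its fibers with weight~$-t$.
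Define
$$\cN(\cF)=\big\{(z,\xi)\in\cF\!:~(\varphi^*\xi)_x=0\in\Omega_{U/B}|_x~
\hbox{for some}~x\in\varphi^{-1}(z)\big\},\qquad e=\rk\,\cF+\dim B.$$

\begin{lmm}\label{conorm_lmm}
The set $\cN(\cF)$ is closed in~$\cF$. It is the disjoint union of the vector bundles
$$\cN_S=\ker\big(\cF|_{Z_S}\lra\Omega_{Z_S/B}\big),$$
each of which has dimension~$e$.
\end{lmm}

{\it Proof.}
The set of pairs $(x,\xi)$ with $(\varphi^*\xi)_x=0$ is closed and $G$-invariant
in $U\times_Z\cF$.
Thus, its image $\cN(\cF)$ under the good quotient map is closed, and it is enough to consider
points $x$ with closed orbits.
If $H$ is the stabilizer of such a point, the covector $(\varphi^*\xi)_x$ is $H$-invariant.
It therefore vanishes if and only if its restriction to~$U^H$ does.
Since $U^H\lra Z_S$ is smooth near~$x$, this means that $\xi\in\cN_S$.\qed

We put
$$\sL(U)=A^{\Gamma\times\T}_{e-1}\big(\cN(\cF)\big).$$
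This group does not depend on~$\cF$.
A surjection $\cF'\lra\cF$ over $\Omega_{Z/B}$ makes $\cN(\cF')$ an affine bundle
over~$\cN(\cF)$ and so induces an isomorphism.
Any two choices of~$\cF$ are dominated by a third.
Any two maps $\cF'\lra\cF$ over~$\Omega_{Z/B}$ are linearly homotopic and
induce the same Gysin pull-back.
Intersection with the zero section of~$\cF$ gives a homomorphism
$$0^!\!:\sL(U)\lra A^{\Gamma\times\T}_{\dim B-1}(Z).$$
If $Z_S$ is closed in~$Z$, let $\{Z_S\}=(-1)^{\dim Z_S/B}[\cN_S]$. Then
\begin{equation}\label{zerosec_e}
0^!\{Z_S\}=c_t(T_{Z_S/B})\cap[Z_S].
\end{equation}

There are three ways to obtain a model $U'$ from a model~$U$.
Each comes with a homomorphism $\sL(U)\lra\sL(U')$.
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} Change the group by a homomorphism $\Gamma'\lra\Gamma$.
\item\label{P2} Change the base by an equivariant morphism $B'\lra B$, and use the Gysin pull-back.
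\item\label{P3} Take $U'=U\times_ZZ'$, where $g\!:Z'\lra Z$ is smooth and equivariant and $Z'$ is quasi-affine.
Given $\cF'\lra\Omega_{Z'/B}$, the kernel $\cF''$ of $\cF'\lra\Omega_g$
surjects onto $g^*\Omega_{Z/B}$ and contains~$\cN(\cF')$.
We use $(-1)^{\dim g}$ times the flat pull-back to $g^*\cF$, transferred to~$\cF''$
through a bundle dominating both.
\end{enumerate}
A {\tt system} $\Theta$ is an assignment of a class $\Theta_U\in\sL(U)$ to each model
that is compatible with \ref{P1}-\ref{P3}.

\begin{lmm}\label{higgs_lmm}
For every $S\in\cS$ and $\ell\in\Q t\oplus\m_S$, there is a system $\Theta^S(\ell)$,
linear in~$\ell$, such that $0^!\Theta^S(\ell)_U$ is the push-forward of
$$\ell\,c_t(T_{\cH_S(U)/B})\cap[\cH_S(U)].$$
It vanishes on $U_{S'}$ unless $S\preceq S'$, and its value on $U_S$ is $\chi(P_S)\,\ell\cap\{0\}$.
\end{lmm}

{\it Proof.}
Write $\cH=\cH_S(U)$.
The tautological covector defines a section $\xi$ of $\Omega_{\cH/B}$ over $\cH\times_Z\cF$,
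which is invariant if $\T$ acts on this bundle with weight~$-t$.
By the $H$-invariance argument in the proof of Lemma~\ref{conorm_lmm},
its zero locus maps into~$\cN(\cF)$, and this map is proper.
Let $\bZ(\xi)$ be the localized top Chern class \cite[Section~14.1]{Fu}.
We define $\Theta^S(\ell)_U$ to be the push-forward of
$$(-1)^{\dim\cH/B}\,\ell\,\bZ(\xi)\cap[\cH\times_Z\cF].$$
The formation of $\cH$ and~$\ell$ commutes with all three operations.
This gives compatibility with \ref{P1} and~\ref{P2}.
In the case of~\ref{P3}, the image of $\xi$ in $\Omega_g$ is a regular section cutting out~$\cF''$,
and so compatibility follows from the multiplicativity of~$\bZ$.
On the zero section of~$\cF$, $(-1)^{\dim\cH/B}\bZ(\xi)$ becomes $c_t(T_{\cH/B})$.
The last claims hold because $\cH_S(U_{S'})=\emptyset$ unless $S\preceq S'$, while
$\cH_S(U_S)=P_S$ lies over the origin.\qed

\subsection{Classification of Systems}
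\label{class_subs}

\begin{prp}\label{class_prp}
Every system has the form $\sum_{S\in\cS}\Theta^S(\ell_S)$ with $\ell_S\in\Q t\oplus\m_S$.
\end{prp}

Divisor classes are not determined by their restrictions to an \'etale cover,
and so the slice theorem alone does not imply this.
We use deformation to the normal cone instead.

\begin{lmm}\label{glue_lmm}
Let $\Theta$ be a system and $U$ a model.
If $\Theta$ vanishes on $(U_S,K_S)$ for every type $S$ that occurs in~$U$, then $\Theta_U=0$.
\end{lmm}

{\it Proof.}
We use induction on the number of types in~$U$, for all models at once.
If there are none, $U$ is empty.
Otherwise, let $S=(H,N)$ be maximal among them.
Then $Z_S=\varphi(U^H)$ is closed, and $G\cdot U^H$ is a closed subvariety of~$U$
smooth over~$B$.

Let $\mathcal D\lra B\times\C$ be the deformation of $U$ to the normal bundle $U_0$ of $G\cdot U^H$.
It is affine over $U\times\C$.
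It carries an action of $\Gamma\times\C^*$, where the second factor scales the fibers of~$U_0$;
denote its equivariant parameter by~$\nu$.
The variety $U_0$ is a bundle over~$Z_S$ with fiber~$U_S$.
Every type of $U_S$ occurs arbitrarily close to the zero section and thus occurs in~$U$.
Therefore, $\mathcal D$ is a model with the same types as~$U$, and
its locus of type~$S$ is $Z_S\times\C$.

By induction and~\ref{P3}, $\Theta_{\mathcal D}$ vanishes over the complement of this locus.
By the excision sequence for Chow groups,
$$\Theta_{\mathcal D}=\delta\cap\{Z_S\times\C\}\qquad\hbox{for some}\quad
\delta\in A^1_{\Gamma\times\C^*\times\T}(Z_S).$$
By \ref{P1} and~\ref{P2}, $\Theta_U$ and $\Theta_{U_0}$ are both given by $\delta\cap\{Z_S\}$.
It remains to show that $\delta=0$.

Let $\mathbf F\lra Z_S$ be the principal $K_S$-bundle of isomorphisms between $U_S$ and
the fibers of~$U_0$. Then
$$U_0\times_{Z_S}\mathbf F=\mathbf F\times U_S$$
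is a model over~$B$ with the group $\Gamma\times K_S\times\C^*$.
The last factor acts trivially on~$\mathbf F$ and by scalars on~$U_S$.
This model can be obtained from $(U_S,K_S)$ by \ref{P1}-\ref{P3}, and so $\Theta$ vanishes on it.
It can also be obtained from~$U_0$ by \ref{P1} and~\ref{P3}, and so
$\delta\cap\{\mathbf F\times0\}=0$.

Embed $U_S\git G$ equivariantly in a representation $A$ of~$K_S$ on which the scalars have
positive weights.
Applying~$0^!$, using~\eqref{zerosec_e}, and pushing forward to $\mathbf F\times A$, we find that
$$\delta\cdot c_t(T_{\mathbf F/B})\cdot e(A)=0\quad\hbox{in}\quad
A^*_{\Gamma\times K_S}(\mathbf F)[\nu,t]=A^*_\Gamma(Z_S)[\nu,t].$$
The second factor is monic in~$t$.
The leading coefficient of the third factor in~$\nu$ is a nonzero integer.
Neither is a zero divisor, and thus $\delta=0$.\qed

We now prove Proposition~\ref{class_prp}.
Extend $\prec$ to a total order on~$\cS$.
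Suppose $\Theta$ vanishes on the slices of all types preceding~$S$.
Only these types occur in $U_S$ away from the origin of $U_S\git G$.
By Lemma~\ref{glue_lmm} and excision,
$$\Theta_{U_S}=\ell\cap\{0\}\qquad\hbox{for some}\quad
\ell\in A^1_{K_S\times\T}(\textnormal{pt})=\Q t\oplus\m_S.$$
By Lemma~\ref{higgs_lmm}, the system $\Theta-\Theta^S(\ell/\chi(P_S))$ vanishes on $U_S$
and on all preceding slices.
After finitely many steps we obtain a system that vanishes on all slices.
It is zero by Lemma~\ref{glue_lmm}.

\subsection{Localized Gysin Maps}
\label{gysin_subs}

Let $F$ be a vector bundle on a Deligne-Mumford stack~$M$ and $\sigma\!:F\lra\O_M$ a cosection.
Denote by $F(\sigma)\subset F$ the set of vectors annihilated by~$\sigma$ and by
$M(\sigma)\subset M$ the zero locus of~$\sigma$.
Kiem and Li \cite[Section~2]{KL} define a homomorphism
$$0^!_\sigma\!:A_*\big(F(\sigma)\big)\lra A_{*-\rk F}\big(M(\sigma)\big)$$
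that commutes with proper push-forwards and flat pull-backs in~$M$; see also~\cite{KO}.
It is the usual Gysin map $0^!_F$ if $\sigma=0$.
If $\sigma$ surjects onto $\O(-\Delta)$ for a Cartier divisor~$\Delta$, then
$0^!_\sigma=-\Delta\cdot0^!_{\ker\sigma}$ on cycles in $\ker\sigma$.
Every integral cycle reduces to one of these two cases after restricting to the closure of
its image in~$M$ and blowing up.
The equivariant version is defined through approximations of the Borel construction.

\begin{lmm}\label{gysin_lmm}
\begin{enumerate}[label=(\alph*)]
\item\label{gys_a} The maps $0^!_\sigma$ commute with refined Gysin pull-backs in~$M$.
\item\label{gys_b} Let $T$ be another vector bundle on~$M$, $p\!:T^*\lra M$ the projection,
and $\xi\!:p^*T\lra\O$ the tautological cosection.
If $c\in A_*(F(\sigma))$ and $p^*c$ is viewed as a class in $p^*F\oplus0\subset p^*(F\oplus T)$, then
$$0^!_{\sigma+\xi}(p^*c)=(-1)^{\rk T}\,0^!_\sigma(c)\in A_*\big(M(\sigma)\big).$$
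\end{enumerate}
\end{lmm}

{\it Proof.}
Suppose $F'\subset F$ is a subbundle annihilated by~$\sigma$ and $c\in A_*(F')$.
Viewing $\sigma$ as a section of $(F/F')^*$, we claim that
\begin{equation}\label{gysin_e}
0^!_\sigma(c)=(-1)^{\rk F/F'}\,\bZ(\sigma)\cap0^!_{F'}(c).
\end{equation}
It is enough to check this in the two cases above.
If $\sigma=0$, both sides equal $e(F/F')\cap0^!_{F'}(c)$.
In the second case, both equal $-\Delta\cdot e(\ker\sigma/F')\cap0^!_{F'}(c)$.

Every class on $F(\sigma)$ is a sum of proper push-forwards of classes to which
\eqref{gysin_e} applies.
The right-hand side of~\eqref{gysin_e} is a bivariant operation, which gives~\ref{gys_a}.
Part~\ref{gys_b} follows from $\bZ(\sigma+\xi)=\bZ(\sigma)\bZ(\xi)$ and
$\bZ(\xi)\circ p^*=\textnormal{id}$.\qed

\subsection{The Conormal Lift of the Virtual Class}
\label{lift_subs}

Let $U$ be a model and $Q=Q_\beta(U)$.
The obstruction theory of $Q$ relative to the product of~$B$ and the smooth stack of curves with
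$G$-bundles is given by $R\pi_*u^*T_{U/B}$.
Since each quasimap lies in a fiber of~$\varphi$, the virtual dimension of~$Q$
is $\beta(\det V)+\dim B$.
Choose an equivariant resolution $F_0\lra F_1$ of $R\pi_*u^*T_{U/B}$ by vector bundles.
Let $C\subset F_1$ be the obstruction cone, so that $[Q]^{\vir}=0^!_{F_1}[C]$.

A local section $\xi$ of $\Omega_{Z/B}$ induces a homomorphism
\begin{equation}\label{cosec_e}
F_1\lra R^1\pi_*u^*T_{U/B}\stackrel{\varphi^*\xi}{\lra}R^1\pi_*\O=\E^*.
\end{equation}
If $\xi=df$, the second arrow is the map on obstructions induced by composing
quasimaps with $f\circ\varphi$.
It thus factors through the absolute obstruction sheaf of~$Q$.
By the cone reduction property \cite[Section~4]{KL}, \eqref{cosec_e} vanishes on the support of~$C$.
By linearity, the same holds for every~$\xi$.

Let $\widehat Q\lra Q$ be the complement of the zero section in~$\E$.
We view it as a principal $\T$-bundle in such a way that $t$ descends to $-\lambda$.
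Over
$$P=\widehat Q\times_Z\cF,$$
the homomorphisms~\eqref{cosec_e} combine into a $(\Gamma\times\T)$-invariant
cosection $\sigma\!:F_1\lra\O_P$.
We obtain a class
\begin{equation}\label{Ploc_e}
\alpha\cap0^!_\sigma\big[C\times_QP\big]\in A^{\Gamma\times\T}_{e+1}\big(P(\sigma)\big).
\end{equation}

By Serre duality, $\sigma$ vanishes at a point $(u,\eta,\xi)$ of~$P$ if and only if
the section $\eta\otimes u^*\varphi^*\xi$ is zero.
Since $u$ is generically semistable, $P(\sigma)$ maps into the set
$$\cN^{ss}=\big\{(z,\xi)\in\cF\!:~(\varphi^*\xi)_x=0~\hbox{for some}~
x\in\varphi^{-1}(z)\cap U^{ss}\big\}\subset\cN(\cF).$$
This set is closed, because $[U^{ss}/G]\lra Z$ is proper.
By Lemma~\ref{conorm_lmm}, $\dim\cN^{ss}\le e$.

A nodal genus-one curve with a nonzero differential has Weierstrass coefficients
$(g_2,g_3)\neq(0,0)$, obtained by marking a point of the coarse curve and stabilizing.
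They are regular functions of the marked point and so do not depend on it.
They define a morphism
$$Q\lra\ov\cM_{1,1}=\big[(\C^2-0)/\T\big]$$
that preserves the Hodge bundles.
Since $Q\lra Z$ is proper, so is
$$P(\sigma)\lra\cN^{ss}\times(\C^2-0).$$
Since $A^{\Gamma\times\T}_{e+1}(\cN^{ss})=0$, excision and homotopy invariance show that the flat pull-back
\begin{equation}\label{lift_e}
A^{\Gamma\times\T}_{e-1}(\cN^{ss})\lra
A^{\Gamma\times\T}_{e+1}\big(\cN^{ss}\times(\C^2-0)\big)
\end{equation}
is an isomorphism.
Let $\Lambda^{ss}_U$ be the class whose image under~\eqref{lift_e} is $-\frac1{24}$ times
the push-forward of~\eqref{Ploc_e}.
Denote its image in $\sL(U)$ by~$\Lambda_U$.
It does not depend on~$\cF$, since $0^!_\sigma$ commutes with flat pull-backs.

\begin{prp}\label{system_prp}
The classes $\Lambda_U$ form a system.
\end{prp}

{\it Proof.}
Since \eqref{lift_e} is injective, it is enough to consider the classes~\eqref{Ploc_e}.
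Compatibility with~\ref{P1} is clear.
For~\ref{P2}, the moduli stack, its relative obstruction theory, and the cosection all
commute with the base change.
The claim is then the pull-back property of localized virtual classes;
see \cite[Theorem~5.2]{KL} and \cite[Section~2]{CKL}.

In the setting of~\ref{P3}, $Q'=Q\times_ZZ'$, because a map from a connected proper curve to
a quasi-affine variety is constant.
It is enough to compare the two classes after pulling back to the affine bundle
of splittings of $\cF'\lra\Omega_g$.
A splitting gives decompositions
$$\cF'=\cF''\oplus\Omega_g,\qquad T_{U'/B}=T_{U/B}\oplus T_g,\qquad
R^1\pi_*u^*T_{U'/B}=R^1\pi_*u^*T_{U/B}\oplus(T_g\otimes\E^*).$$
We can thus compute the localized class in $F_1'=F_1\oplus(T_g\otimes\E^*)$.

Since $Q'\lra Q$ is smooth and the obstruction theories are compatible,
the cone $C'\subset F_1'$ projects isomorphically onto the pull-back of~$C$.
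The other projection, $F_1'\lra T_g\otimes\E^*$, is given by homomorphisms of
the form~\eqref{cosec_e} and so vanishes on the support of~$C'$.
Therefore, $[C']$ is the pull-back of~$[C]$, placed in $F_1\oplus0$.
The cosection for~$U'$ is the sum of the cosection on $F_1$ defined by~$\cF''$
and the tautological pairing between $\Omega_g$ and~$T_g$.
By Lemma~\ref{gysin_lmm}\ref{gys_b}, the localized class for $U'$ is $(-1)^{\dim g}$ times
the pull-back of the localized class for~$U$.\qed

\subsection{Equivariant Computations}
\label{comp_subs}

For $U=V$ and $U=U_S$, let
$$\Phi_U=\int_Z0^!\Lambda_U,$$
where the integral is equivariant for~$\rho$ and for the connected center of~$K_S$,
respectively.
In both cases the origin is the only fixed point of~$Z$.
The function $\Phi_U$ is polynomial in~$t$ and homogeneous of degree one.
Its $1$-jet at $t=0$ and its value at $\mu=-t/a$ compute the two kinds of invariants
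in Theorem~\ref{main_thm}.

\begin{prp}\label{value_prp}
For every $S\in\cS$, $\Phi_{U_S}\equiv tF_S-M_S$ modulo~$t^2$.
For every GLSM,
$$\lr{\alpha}^W_\beta=\Phi_V\big|_{\mu=-1/a,\;t=1}.$$
\end{prp}

{\it Proof.}
The cosection $\sigma$ vanishes along the zero section of~$\cF$.
By Lemma~\ref{gysin_lmm}\ref{gys_a}, the push-forward of $\alpha\cap[Q]^{\vir}$ to
$Z\times\ov\cM_{1,1}$ is thus
$$-24\;0^!\Lambda_U\big|_{t=-\lambda}\times\big[\ov\cM_{1,1}\big].$$
The first claim now follows from $\int_{\ov\cM_{1,1}}\lambda=\frac1{24}$.

For the second claim, embed $Z=V\git G$ equivariantly in a representation~$A$ of~$\C^*$
so that $W$ is the restriction of a linear function of weight~$a$, and take $\cF=Z\times A^*$.
Restrict the action of $\C^*\times\T$ to the one-dimensional torus $\T'$ given by $\mu=-t/a$;
it is an $a$-fold cover of~$\T$.
The constant section $s_W=dW$ of~$\cF$ is $\T'$-invariant.
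Furthermore, $Q^W_\beta=[\widehat Q/\T']$, and the restriction of $\sigma$ along $s_W$
is the cosection defining $[Q^W_\beta]^{\loc}$.

The set $s_W^{-1}(\cN^{ss})$ is the image in $Z$ of the critical locus of $W$ on $[V^{ss}/G]$.
It is finite by~\ref{G1} and $\rho$-invariant.
By~\ref{G2}, it is contained in~$\{0\}$.
Thus,
$$s_W^!\Lambda^{ss}_V=c\,t\cap[0]\in A^{\T'}_{-1}(\{0\})\qquad\hbox{for some}\quad c\in\Q.$$
By Lemma~\ref{gysin_lmm}\ref{gys_a}, the push-forward of $\alpha\cap[Q^W_\beta]^{\loc}$ to
$[(\C^2-0)/\T']$ is $-24\,c\,t$.
The degree of $t$ on this stack is $-1/(24a)$, and so $\lr{\alpha}^W_\beta=c$.

On the other hand, $s_W$ is equivariantly homotopic to the zero section.
Therefore, $s_W^!\Lambda_V^{ss}$ and $0^!\Lambda_V$ agree in $A^{\T'}_{-1}(Z)$.
Integrating over~$Z$ gives $c\,t=\Phi_V|_{\mu=-t/a}$.\qed

We can now conclude the proof of Theorem~\ref{main_thm}.
By Propositions~\ref{system_prp} and~\ref{class_prp},
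$\Lambda=\sum_S\Theta^S(\ell_S)$ for some $\ell_S\in\Q t\oplus\m_S$.
By Lemma~\ref{higgs_lmm},
\begin{equation}\label{final_e}
\Phi_U=\sum_{S\in\cS}\int_{\cH_S(U)}\ell_S\,c_t(T\cH_S)
\end{equation}
for $U=V$ and for every slice $U=U_{S'}$.
For the slices, \eqref{final_e} and the first claim of Proposition~\ref{value_prp}
show that $(\ell_S)_{S\in\cS}$ solves~\eqref{rec_e}.
The solution is unique because \eqref{rec_e} is triangular.
For $U=V$, \eqref{final_e} and the second claim of Proposition~\ref{value_prp} give~\eqref{main_e}.

\end{document}
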